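# Critical Ising dynamics on random regular graphs: sharp mixing time and limit profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$, we prove that continuous-time Glauber dynamics for the critical Ising model on a $d$-regular expander with $n$ vertices mixes in time $O(\sqrt n)$. The best previous bound was $O(n^{1+2/(d-2)}\log n)$. On random $d$-regular graphs we determine the mixing time and the spectral gap up to a factor $1+o(1)$. On the time scale $\sqrt n$, the worst-case total variation distance converges to that of the diffusion $dy=-y^3dt+dB$ started from infinity. In particular, there is no cutoff.

## 1. Introduction

Fix $d\ge3$ and put $\theta=1/(d-1)$ and $\beta=\operatorname{artanh}\theta$. On a simple $d$-regular graph $G=(V,E)$ with $n$ vertices, the critical Ising measure is
$$\pi(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v\Big),\qquad\sigma\in\{\pm1\}^V.$$
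Let $\sigma^v$ be $\sigma$ with the spin at $v$ flipped. Heat-bath Glauber dynamics $(\sigma_t)$ resamples each spin at rate one, so it flips $v$ at rate $c_v(\sigma)=\pi(\sigma^v)/(\pi(\sigma)+\pi(\sigma^v))$. Write $P_t$ for its semigroup and $\mathcal E$ for its Dirichlet form, and set
$$\operatorname{dist}(t)=\max_\sigma\|P_t(\sigma,\cdot)-\pi\|_{TV},\qquad t_{\rm mix}(\varepsilon)=\inf\{t:\operatorname{dist}(t)\le\varepsilon\}.$$

### Previous results

We quote all bounds in continuous time. On random regular graphs the mixing time is $O(\log n)$ above the critical temperature [MS] and exponential below it [GM]. At criticality the following was known.

* **Upper bounds.** Polynomial bounds for all graphs of maximum degree $d$ were obtained in [BBD1, PS1], building on [BD]. Chen, Chen, Yin and Zhang [CCYZ] proved $O(n^{2+4/(d-2)}\log n)$. The influence bounds of Bencs et al. [B+] and Pei [P] improve this to $O(n^{1+2/(d-2)}\log n)$; see [P, Corollary 1.3]. I know of no better bound for random regular graphs.
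* **Lower bound.** Prodromidis and Sly [PS2] found the limit law of the magnetization on random regular graphs, and deduced $t_{\rm mix}\ge c\sqrt n$.
* **The complete graph.** Here the order $\sqrt n$ and the absence of cutoff are known [LLP, DLP]. The proofs use the fact that the magnetization is itself a Markov chain, which fails on sparse graphs. A limit profile is known at high temperature [KP].

### New results

Let $A$ be the adjacency matrix of $G$. Call $G$ a *$\gamma$-expander* if the second largest eigenvalue of $A$ is at most $d-\gamma$, where $\gamma>0$.

**Theorem A.** *There are $c,C>0$, depending only on $d$ and $\gamma$, such that the following holds on every $d$-regular $\gamma$-expander. If $\pi(f^2)=1$ and $H=\operatorname{Ent}_\pi(f^2)$, then*
$$H+H^{3/2}\le C\sqrt n\,\mathcal E(f,f).\tag{1}$$
*Moreover, for all $t>0$,*
$$\max_{\sigma,\sigma'}\Big|\frac{P_{t\sqrt n}(\sigma,\sigma')}{\pi(\sigma')}-1\Big|\le \exp(Ct^{-2}-ct).\tag{2}$$
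*In particular, $t_{\rm mix}(\varepsilon)=O(\sqrt n)$.*

The diffusion $dy=-y^3dt+dB$ comes down from infinity: the increasing limit of its solutions as $y_0\to+\infty$ is finite at every positive time [BCJ, Appendix A]. Let $\Psi(t)$ be the total variation distance between the law of this limit at time $t$ and the invariant law, which is proportional to $e^{-y^4/2}dy$. Let $g_*$ be the spectral gap of this diffusion.

On the infinite $d$-regular tree with root $o$, sample $\sigma$ from the Gibbs measure, which is unique at $\beta$. Run the dynamics from $\sigma$ and from $\sigma^o$ under the standard monotone coupling. Let $N_T$ be the number of disagreements at time $T$. Define
$$D(T)=2\,\mathbb E[c_o(\sigma)N_T],\qquad D=\lim_{T\to\infty}D(T),\qquad \kappa=\frac{(d-1)(d-2)}{12d^2},\qquad \mathfrak c_d=\sqrt{8\kappa}\,D.$$
We show that the limit exists and that $0<D\le1$. Finally, let
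$$\operatorname{cyc}(G)=\sum_{\text{cycles }\mathcal C\subset G}\theta^{|\mathcal C|}.$$

**Theorem B.** *Fix $\gamma>0$ and $\alpha\in(0,1/2)$. Along any sequence of $d$-regular $\gamma$-expanders with $n\to\infty$ and $\operatorname{cyc}(G)\le n^\alpha$,*
$$\operatorname{dist}(t\sqrt n)\to\Psi(\mathfrak c_dt)\qquad\text{for every }t>0.$$
*The distance from the all-plus start has the same limit. The function $\Psi$ is a continuous, strictly decreasing bijection from $(0,\infty)$ to $(0,1)$, and for every $\varepsilon\in(0,1)$,*
$$\frac{t_{\rm mix}(\varepsilon)}{\sqrt n}\to\frac{\Psi^{-1}(\varepsilon)}{\mathfrak c_d},\qquad \sqrt n\cdot\mathrm{gap}\to\mathfrak c_d\,g_*.$$
*In particular, there is no cutoff.*

**Corollary C.** *For every $d\ge3$, these limits hold in probability for the uniform random $d$-regular graph.*

Unlike the earlier upper bounds, these results require expansion. They do not determine the worst-case exponent over all bounded-degree graphs.

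### Method

The strategy is that of Barrera, da Costa and Jara [BCJ] for one-dimensional Langevin dynamics at a degenerate minimum. One rescales until the nonlinear drift and the noise balance, which sends the initial condition to infinity. A superlinear differential inequality, uniform in the small parameter, then brings the process down, and the total variation profile passes to the limit. Here that inequality is (1). It forces the relative entropy of the whole spin system to satisfy $H'\le-cH^{3/2}$ in rescaled time.

To carry this out we must show that the magnetization is the only slow variable. The main new input is Lemma 2(b). It says that the covariance matrix times the graph Laplacian stays bounded up to criticality, uniformly in the external field. Section 5 finds the effective potential of the slow variable, and Section 7 its effective dynamics.

## 2. Notation and standard tools

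Put $M=\sum_v\sigma_v$, $S=n^{-3/4}M$ and $\nabla_vf=f(\sigma^v)-f(\sigma)$. The generator is $L=\sum_vc_v\nabla_v$. Set
$$\Gamma(f,g)=\tfrac12\sum_vc_v\nabla_vf\,\nabla_vg,\qquad\mathcal E(f,g)=\pi(\Gamma(f,g)),\qquad\mathcal E_n=\sqrt n\,\mathcal E,$$
and abbreviate $\mathcal E(f)=\mathcal E(f,f)$. For any measure $\mu$ let $\mathcal D_\mu(f)=\sum_v\mu((\nabla_vf)^2)$. The rates are bounded below, so $\mathcal D_\pi\le C\mathcal E$. Also $\mathcal E(M)\le n$.

We fix an integer $k\ge5$. For Theorem A take $k=5$. For Theorem B take $k$ with $(1-\alpha)(1-2/k)>1/2$. Constants $c,C$ may depend on $d,\gamma,k$.

We use the following known results.

**(T1) Griffiths and GHS inequalities.** For a ferromagnet in a uniform field $h\ge0$, magnetizations and spin covariances are nonnegative, and magnetizations are concave in $h$.

**(T2) [BD, Theorem 1.1].** Let $\mu$ be an Ising measure on $G$ at inverse temperature in $[0,\beta]$, with an arbitrary field. Suppose the zero-field covariance matrix has row sums at most $\chi$. Then $\operatorname{Ent}_\mu(f^2)\le C(d,\chi)\mathcal D_\mu(f)$.

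**(T3) [BGL, OV].** Let $\mu\propto e^{-U}dx$ on Euclidean space and $I(F)=\int|\nabla F|^2/F\,d\mu$.

* If $\nabla^2U\succeq\frac12$, then $\operatorname{Ent}_\mu F\le I(F)$ (Bakry–Émery).
* Adding a bounded function to $U$ multiplies this constant by at most the exponential of its oscillation (Holley–Stroock).
* If $\nabla^2U\succeq-C$, $\mu(F)=1$ and second moments are finite, then $\operatorname{Ent}_\mu F\le W_2\sqrt{I(F)}+\frac C2W_2^2$. Here $W_2$ is the Wasserstein distance between $F\mu$ and $\mu$ (the HWI inequality).

**(T4) Entropy inequality.** If $\mu(f^2)=1$, then $\mu(f^2Z)\le\operatorname{Ent}_\mu(f^2)+\log\mu(e^Z)$. Consequently, if $\log\mu(e^{z(Z-\mu Z)})\le\chi z^2/2$ for all real $z$, then for every $f$,
$$\operatorname{Cov}_\mu(f^2,Z)^2\le2\chi\,\mu(f^2)\operatorname{Ent}_\mu(f^2).$$

## 3. Comparison with the tree

Let $\Lambda(h)=n^{-1}\log\pi(e^{hM})$. For $s\in(-1,1)$ put
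$$h(s)=\operatorname{artanh}s-(d-1)\operatorname{artanh}(\theta s),\qquad\text{so that}\qquad h'(s)=\frac{(1-\theta^2)s^2}{(1-s^2)(1-\theta^2s^2)}.$$
This is an increasing bijection onto $\mathbb R$. Define an even function $\Phi$ by
$$\Phi(h(s))=-\tfrac12\log(1-s^2)+\tfrac{d-1}2\log(1-\theta^2s^2)-\tfrac{d-2}2\log(1+\theta s^2).$$
Differentiation gives $\Phi'(h(s))=(1+\theta)s/(1+\theta s^2)$. Hence $\Phi'(h)\le Ch^{1/3}$ for $h\ge0$, and $\Phi'(h)\sim(h/4\kappa)^{1/3}$ as $h\downarrow0$.

**Lemma 1.** *On every $d$-regular graph, $0\le\Phi-\Lambda\le\operatorname{cyc}(G)/n$. For $h>0$ we have $0\le\Lambda'(h)\le Ch^{1/3}$ and $0\le\Lambda''(h)\le Ch^{-2/3}$. Also $\pi(e^{cS^4})\le2$.*

*Proof.* We begin with the cavity bound used in [CDKP, P]. Fix $h=h(s)\ge0$. For a subgraph $G'$, let $x_v^{G'}$ be the $\operatorname{artanh}$ of the magnetization at $v$ in field $h$.

For an edge $e=vw$ of $G'$, this magnetization equals $(\langle\sigma_v\rangle+\theta\langle\sigma_w\rangle)/(1+\theta\langle\sigma_v\sigma_w\rangle)$, with expectations taken in $G'-e$. By (T1),
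$$x_v^{G'}\le x_v^{G'-e}+\operatorname{artanh}(\theta\tanh x_w^{G'-e}).$$
The vertex $w$ has degree at most $d-1$ in $G'-e$. Induction on the number of edges therefore gives $x_v^{G'}\le h+\deg_{G'}(v)\operatorname{artanh}(\theta s)$. Thus $\Lambda'\le\Phi'$ on $[0,\infty)$.

So $\Phi-\Lambda$ vanishes at $0$ and is nondecreasing on $[0,\infty)$. As $h\to\infty$,
$$\Phi(h)-h\to\tfrac d2\log(1+\theta)-\log2,\qquad\Lambda(h)-h\to n^{-1}\log\pi(\text{all plus}).$$
By the high-temperature expansion, $\pi(\text{all plus})=(1+\theta)^{dn/2}2^{-n}/\sum_F\theta^{|F|}$, where $F$ ranges over edge sets with all degrees even. Each such $F$ is an edge-disjoint union of cycles, so
$$\sum_F\theta^{|F|}\le\prod_{\mathcal C}(1+\theta^{|\mathcal C|})\le e^{\operatorname{cyc}(G)}.$$
This proves the first claim.

Concavity of $\Lambda'$ gives $\Lambda''(h)\le\Lambda'(h)/h$. Finally, $\log\pi(e^{zS})=n\Lambda(zn^{-3/4})\le C|z|^{4/3}$, so $\pi(|S|>x)\le2e^{-cx^4}$ by Chernoff's bound. ∎

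## 4. Removing the slow mode

Let $\delta\in(0,\beta)$, $b=\beta-\delta$ and $\tau=\tanh b$. Then $(d-1)\tau\le1-\delta$.

Let $\mu_\xi$ be the Ising measure at inverse temperature $b$ with field $\xi\in\mathbb R^V$. Write $Z_b(\xi)$ for its partition function, $m(\xi)=\nabla\log Z_b$ for its mean, and $\Sigma(\xi)=\nabla^2\log Z_b$ for its covariance matrix. Let $\Delta=dI-A$.

**Lemma 2.** *The following hold uniformly in $\xi$.*

*(a) $\|\Sigma\|_{\infty\to\infty}\le3/\delta$, and $\sum_{v_1,\dots,v_j}|\partial_{v_1}\cdots\partial_{v_j}m_u|\le C(d,\delta,j)$ for all $u$ and $j\ge1$.*

*(b) $\|\Sigma\Delta\|_{\infty\to\infty}\le5d$.*

*Proof.* Put $g(x)=\operatorname{artanh}(\tau\tanh x)$. All derivatives of $g$ are bounded, and $0<g'\le\tau$. We use Weitz's recursion [W] over self-avoiding paths $\omega=(\omega_0,\dots,\omega_\ell)$ starting at $u$:
$$m_u=\tanh x_{(u)},\qquad x_\omega=\xi_{\omega_\ell}+b_\omega+\sum_{\omega'}g(x_{\omega'}).\tag{3}$$
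The sum is over self-avoiding one-step extensions of $\omega$, and $b_\omega$ does not depend on $\xi$.

To recall why (3) holds, split $u$ into one pinned copy per incident edge. Telescope the ratio of the partition functions with $\sigma_u=+1$ and $\sigma_u=-1$ by flipping the copies one at a time. Each factor is $e^{2g(x)}$, where $\tanh x$ is the magnetization of a neighbour in $G-u$, with extra fields $\pm b$ at the other neighbours. Now iterate.

(a) Let $a_j$ be the supremum of $\sum_{v_1,\dots,v_j}|\partial_{v_1}\cdots\partial_{v_j}x_\omega|$ over $\xi$ and over paths of positive length. It is finite because the recursion has finite depth. Such paths have at most $d-1$ extensions, so the chain rule gives $a_1\le1+(1-\delta)a_1$. For $j\ge2$ it gives
$$a_j\le(1-\delta)a_j+\text{(a fixed polynomial in }a_1,\dots,a_{j-1}).$$
Thus $a_1\le1/\delta$ and $a_j\le C(d,\delta,j)$. One more step at the root proves (a).

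(b) Let $(W_\ell)$ be the non-backtracking random walk from $u$. For $\ell\ge1$ put
$$w_\ell=\mathbf 1\{W_0,\dots,W_\ell\text{ distinct}\}\prod_{j=1}^\ell(d-1)\,g'(x_{(W_0,\dots,W_j)}).$$
This sequence is adapted to the walk, nonincreasing, $[0,1]$-valued, and zero for $\ell\ge n$. Differentiating (3) gives, for $y\in\mathbb R^V$,
$$(\Sigma y)_u=(1-m_u^2)\Big(y_u+\frac d{d-1}\,\mathbb E\sum_{\ell\ge1}w_\ell\,y(W_\ell)\Big).$$
Take $y=\Delta\phi$ with $\|\phi\|_\infty\le1$, and let $R_\ell=(d-1)\phi(W_\ell)-\phi(W_{\ell-1})$. Then $|R_\ell|\le d$ and
$$\mathbb E[R_\ell-R_{\ell+1}\mid W_0,\dots,W_\ell]=\Delta\phi(W_\ell).$$
The expectation in the formula for $(\Sigma y)_u$ is therefore $\mathbb E\sum_\ell w_\ell(R_\ell-R_{\ell+1})$. By summation by parts and monotonicity of $w_\ell$, its absolute value is at most $2d$. Hence $|(\Sigma\Delta\phi)_u|\le2d+\frac32\cdot2d=5d$. ∎

**Proposition 3.** *There is $a=a(d,\gamma,k)>0$ with the following property. On a $\gamma$-expander, for $h\in\mathbb R$, let*
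$$\nu_h(\sigma)\propto\pi(\sigma)e^{-aM^2/2n+hM},\qquad\psi(h)=n^{-1}\log\pi(e^{-aM^2/2n+hM}).$$
*Then, uniformly in $h$,*

*(i) $\operatorname{Ent}_{\nu_h}(f^2)\le C\mathcal D_{\nu_h}(f)$ for all $f$;*

*(ii) $|\psi^{(j)}(h)|\le C$ for $1\le j\le k$.*

The Gaussian decomposition below follows [BB]. Removal of the top eigenvector was used for large $d$ in [BBD2]. Lemma 2(b) is what gives all $d\ge3$ and all expanders.

*Proof.* Use the normalized norms $\|y\|_p=(n^{-1}\sum_v|y_v|^p)^{1/p}$. Let $\Pi$ be the orthogonal projection onto $\mathbf 1^\perp$, and put
$$K=\delta(A+dI)\Pi\succeq0,\qquad\Delta^+=\frac1{2d}\sum_{j\ge0}\Big(I-\frac\Delta{2d}\Big)^j\Pi.$$
The $j$-th summand has norm at most $(1-\gamma/2d)^j$ on $\ell^2$ and at most $2$ on $\ell^\infty$. By Riesz–Thorin interpolation, $\|\Delta^+\|_{p\to p}\le C(d,\gamma,p)$ for $2\le p<\infty$. Also $\Delta^+\Delta=\Pi$.

By Lemma 2 and transposition, $\|\Delta\Sigma\|_{1\to1}\le5d$ and $\|\Delta\Sigma\|_{\infty\to\infty}\le6d/\delta$. Interpolating again,
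$$\|K\Sigma\|_{p\to p}=\delta\,\|(A+dI)\Delta^+\Delta\Sigma\|_{p\to p}\le C(d,\gamma,p)\,\delta^{1/p}.$$
Fix $\delta$ so small that
$$\|K\Sigma(\xi)\|_{p\to p}\le\tfrac12\qquad\text{for all }\xi\text{ and all }p=2k/j,\ 1\le j\le k.\tag{4}$$

Set $a=2d\delta$. Then $\frac12\sigma\cdot K\sigma=\frac\delta2\sigma\cdot A\sigma-aM^2/2n+\text{const}$. Gaussian integration gives
$$\nu_h=\int\mu_{K^{1/2}z+h\mathbf 1}\,\varrho_h(dz),\qquad\varrho_h(dz)\propto e^{-|z|^2/2}Z_b(K^{1/2}z+h\mathbf 1)\,dz.$$
The potential of $\varrho_h$ has Hessian $I-K^{1/2}\Sigma K^{1/2}\succeq\frac12$, because (4) bounds the spectral radius of $K\Sigma$.

(i) Write $\mu=\mu_{K^{1/2}z+h\mathbf 1}$ and $F(z)=\mu(f^2)$. Then $\nabla F=K^{1/2}\operatorname{Cov}_\mu(f^2,\sigma)$. Since $\Sigma\preceq3/\delta$ for all fields, (T4) gives $|\nabla F|^2\le CF\operatorname{Ent}_\mu(f^2)$. By (T3) and (T2),
$$\operatorname{Ent}_{\nu_h}(f^2)=\int\operatorname{Ent}_\mu(f^2)\,d\varrho_h+\operatorname{Ent}_{\varrho_h}F\le C\int\operatorname{Ent}_\mu(f^2)\,d\varrho_h\le C\mathcal D_{\nu_h}(f).$$

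(ii) Run the Langevin diffusion of $\varrho_h$, with the same noise for all $h$:
$$dz_t=(-z_t+K^{1/2}m(\xi_t))\,dt+\sqrt2\,dB_t,\qquad z_0=0,\qquad\xi_t=K^{1/2}z_t+h\mathbf 1.$$
The noise is additive and the drift is smooth and Lipschitz, so $\xi_t$ is pathwise smooth in $h$. Its $h$-derivatives satisfy
$$\xi_t^{(j)}=\mathbf 1_{\{j=1\}}\mathbf 1+\int_0^te^{-(t-s)}K\big(\Sigma(\xi_s)\xi_s^{(j)}+\mathcal R_{j,s}\big)ds.\tag{5}$$
Here $\mathcal R_{j,s}$ is a finite sum of terms $\nabla^rm(\xi_s)[\xi_s^{(j_1)},\dots,\xi_s^{(j_r)}]$ with $r\ge2$, $j_i\ge1$ and $\sum j_i=j$.

The tensor $\nabla^rm$ is symmetric in its $r+1$ indices. By Lemma 2(a), its absolute sum with any one index fixed is bounded. Hölder's inequality, with weights $|\nabla^rm|$ on $V^{r+1}$, and duality give
$$\|\nabla^rm[y_1,\dots,y_r]\|_{2k/j}\le C\prod_i\|y_i\|_{2k/j_i}.$$
Take the supremum in (5) over a bounded time interval and absorb the linear term using (4). By induction on $j\le k$, we get $\|\xi_t^{(j)}\|_{2k/j}\le C$, uniformly in $t$, $h$ and the noise.

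Hence $h\mapsto\mathbb E[n^{-1}\sum_vm_v(\xi_t)]$ has uniformly bounded derivatives of orders $0,\dots,k$. By ergodicity it converges pointwise to $\nu_h(M)/n=\psi'(h)$ as $t\to\infty$. The Arzelà–Ascoli theorem gives (ii). ∎

## 5. The effective potential

Let $\sigma\sim\pi$, and let $\zeta$ be an independent standard Gaussian. Define
$$Y=\frac Mn+\frac\zeta{\sqrt{an}},\qquad X=n^{1/4}Y=S+\epsilon_n\zeta,\qquad\epsilon_n=(a\sqrt n)^{-1/2}.$$
Given $Y=y$, the law of $\sigma$ is $\nu_{ay}$. The density of $Y$ is $\sqrt{an/2\pi}\,e^{-nu(y)}$, where
$$u(y)=ay^2/2-\psi(ay).$$
So the law of $X$ is $\lambda_n\propto e^{-U}dx$, with $U(x)=nu(n^{-1/4}x)$.

The function $u$ is even. It satisfies $0\le u(0)\le a/2$, $|u'(y)-ay|\le a$, $u''\le a$, and $|u^{(j)}|\le C$ for $2\le j\le k$. Let
$$u^*(h)=\max_y(hy-u(y)),\qquad q(h)=n^{-1}\log\mathbb Ee^{nhY}=\Lambda(h)+h^2/2a.$$
Uniformly for $h$ in a bounded set,
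$$q(h)=u^*(h)+O(n^{-1}\log n).\tag{6}$$
The lower bound follows from $u''\le a$. The upper bound holds because $hy-u(y)$ decays with slope at least $a$ outside a fixed interval.

**Proposition 4.** *On every $\gamma$-expander, $u''(y)\ge c\min(y^2,1)-C/\sqrt n$ for all $y$.*

*Proof.* Under $\nu_h$, the conditional field on a spin given all the others is at least $h-d\beta-a$. So $\psi'(h)\to1$ as $h\to\infty$, uniformly in $G$. Since $\psi'\le1$, $\psi''\ge0$ and $|\psi'''|\le C$, we have $(\psi'')^2\le2C(1-\psi')$. Hence $u''(y)\ge a/2$ for $|y|\ge y_0$, with $y_0$ independent of $G$.

Suppose the proposition fails. Then there are $\gamma$-expanders $G_j$ and points $y_j\ge0$ with
$$u_j''(y_j)<j^{-1}\min(y_j^2,1)-j/\sqrt{n_j}.\tag{7}$$
Necessarily $n_j\to\infty$ and $(y_j)$ is bounded. Pass to a subsequence along which $y_j\to y_*$ and $u_j\to u_\infty$ in $C^4_{\rm loc}$.

By (6), $q_j\to q_\infty:=u_\infty^*$. By Lemma 1, $q_\infty$ is $C^1$, and for $0<h<h'$,
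$$h/a\le q_\infty'(h)\le Ch^{1/3}+h/a,\qquad0<q_\infty'(h')-q_\infty'(h)\le(Ch^{-2/3}+1/a)(h'-h).$$
Any maximizer of $hy-u_\infty(y)$ is a subgradient of $q_\infty$ at $h$, so it equals $q_\infty'(h)$. Thus $u_\infty'$ is the inverse function of $q_\infty'$. The last display then gives $u_\infty''(y)\ge c\min(y^2,1)$.

By (7), $u_\infty''(y_*)\le0$. Therefore $y_*=0$, $u_\infty''(0)=0$ and $u_\infty^{(4)}(0)\ge2c$. Since $u_j'''(0)=0$, for large $j$ we have $u_j''(y_j)\ge u_j''(0)+cy_j^2/2$. Together with (7), this gives $\sqrt{n_j}\,u_j''(0)\le-j$.

Consequently $U_j''(x)\le-j+Cx^2$, so the even density of $X$ is nondecreasing on $[0,\sqrt{j/C}]$. For fixed $R$ and large $j$ it follows that $\mathbb P(|X|\le R)\le R\sqrt{C/j}\to0$. This contradicts the bound $\mathbb EX^2\le C$ from Lemma 1. ∎

Let $\lambda(dx)=\rho(x)dx$ be the probability measure with $\rho\propto e^{-\kappa x^4}$. The next statement is a deterministic local version of the limit theorem of [PS2] for random regular graphs.

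**Proposition 5.** *Under the hypotheses of Theorem B, the density of $\lambda_n$ converges locally uniformly to $\rho$.*

*Proof.* Let $q_0=\Phi+h^2/2a$, and let $u_0$ be its Legendre transform. Then $u_0'(y(s))=h(s)$, where
$$y(s)=\frac{(1+\theta)s}{1+\theta s^2}+\frac{h(s)}a.$$
Since $y'(0)\ne0$, the function $u_0$ is analytic near $0$, with $u_0(y)=\kappa y^4+O(y^6)$.

By Lemma 1 and (6), $|u^*-q_0|\le\eta:=Cn^{\alpha-1}$ on $[-1,1]$. Put $w=u-u_0$. Taking $h=u_0'(y)$ in $u(y)\ge hy-u^*(h)$ shows that $w\ge-\eta$ on a fixed neighbourhood of $0$.

For $0<h\le1/2$, let $y_h$ maximize $hy-u(y)$. Then $u(y_h)=hy_h-u^*(h)\le u_0(y_h)+\eta$. Since $y_h$ is a subgradient of $u^*$ at $h$, convexity gives
$$q_0'(h/2)-4\eta/h\le y_h\le q_0'(2h)+2\eta/h.$$
Let $r=\eta^{1/k}$ and take $h=4\kappa(2^ir)^3$ for $i=1,\dots,k$. Then $\eta/h=o(r)$, so for large $n$,
$$y_h\in[\tfrac34\,2^ir,\ \tfrac43\,2^ir].$$

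We have found $k$ points in $[0,Cr]$, at mutual distances at least $cr$, at which $|w|\le\eta$. On $[-Cr,Cr]$, $w$ differs from its Taylor polynomial of degree $k-1$ by $O(r^k)=O(\eta)$. Lagrange interpolation gives $|w^{(j)}(0)|\le C\eta r^{-j}$ for $j<k$. By the choice of $k$,
$$\sup_{|y|\le r}|w''(y)|\le C\eta^{1-2/k}=o(n^{-1/2}).$$
Since $n^{1/4}r\to\infty$, we get $U''(x)\to12\kappa x^2$ locally uniformly. Evenness of $U$ and tightness of $X$ complete the proof. ∎

## 6. Proof of Theorem A

Averaging Proposition 3(i) over $X$, together with the Poincaré inequality that it implies, gives
$$\mathbb E\operatorname{Ent}(f^2\mid X)\le C\mathcal E(f),\qquad\mathbb E\operatorname{Var}(f\mid X)\le C\mathcal E(f).\tag{8}$$
For $\hat f(x)=\mathbb E[f\mid X=x]$ we have
$$\hat f'(x)=\epsilon_n^{-2}\operatorname{Cov}(f,S\mid X=x).\tag{9}$$
Since $\psi''\le C$ everywhere, the conditional law of $S$ satisfies the hypothesis of (T4) with $\chi=C\epsilon_n^2$. Combining this with (8) and (9),
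$$\int(\hat f')^2d\lambda_n\le C\mathcal E_n(f),\qquad\int\frac{(F')^2}F\,d\lambda_n\le C\mathcal E_n(f)\quad\text{for }F=\widehat{f^2}.\tag{10}$$

**Proof of (1).** We may assume $n$ is large, since the finitely many remaining graphs only affect $C$. We have
$$H=\mathbb E\operatorname{Ent}(f^2\mid X)+\operatorname{Ent}_{\lambda_n}F.$$
By Proposition 4, $U''\ge-C$ everywhere and $U''\ge1$ outside a fixed interval. Adding a fixed bounded function to $U$ therefore makes its second derivative at least $\frac12$. By (T3), (8) and (10), $H\le C\mathcal E_n(f)$. This proves (1) whenever $H$ is below any fixed constant.

By (T4) and Lemma 1, $\pi(f^2S^4)\le C(1+H)$. So
$$W_2(F\lambda_n,\lambda_n)^2\le2\pi(f^2S^2)+2\pi(S^2)+4\epsilon_n^2\le C(1+H)^{1/2}.$$
The HWI inequality now gives
$$H\le Cn^{-1/2}\mathcal E_n(f)+C(1+H)^{1/4}\mathcal E_n(f)^{1/2}+C(1+H)^{1/2}.$$
If $H$ exceeds a large constant, one of the first two terms is at least $H/3$. Since $H\le\log(1/\min\pi)\le Cn$, either case yields $\mathcal E_n(f)\ge cH^{3/2}$. This proves (1).

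**Proof of (2).** We follow the method of [DS]. By (1) and Young's inequality, for all $f$ and all $\eta>0$,
$$\operatorname{Ent}_\pi(f^2)\le\eta\,\mathcal E_n(f)+C\eta^{-2}\pi(f^2).$$
Let $f>0$, $f_s=P_{s\sqrt n}f$ and $p=p(s)=2(1-s/t)^{-3}$ for $0\le s<t$. Use the Stroock–Varopoulos inequality $\mathcal E(f,f^{p-1})\ge4(p-1)p^{-2}\mathcal E(f^{p/2})$ and take $\eta=4(p-1)/p'$. With norms in $L^p(\pi)$,
$$\frac d{ds}\log\|f_s\|_{p}\le\frac{p'}{p^2}\cdot\frac{\operatorname{Ent}_\pi(f_s^p)-\eta\,\mathcal E_n(f_s^{p/2})}{\pi(f_s^p)}\le C\frac{(p')^3}{p^4}\le\frac C{t^3}.$$
Hence $\|P_{t\sqrt n}\|_{1\to2}=\|P_{t\sqrt n}\|_{2\to\infty}\le e^{C/t^2}$.

The log-Sobolev inequality in (1) also gives $\|P_{t\sqrt n}-\pi\|_{2\to2}\le e^{-ct}$. Splitting the time into three equal parts bounds $\|P_{t\sqrt n}-\pi\|_{1\to\infty}$, which is the left side of (2). ∎

## 7. The effective dynamics

In this section and the next, assume the hypotheses of Theorem B.

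We correct $S$ by letting it relax for a fixed microscopic time $T$. Put $S_T=P_TS$. The spectral theorem and $\mathcal E(S)\le n^{-1/2}$ give, in $L^2(\pi)$,
$$\|S_T-S\|_2^2\le Tn^{-1/2},\qquad\|LS_T\|_2^2\le T^{-1}n^{-1/2}.\tag{11}$$

**Lemma 6.** *For fixed $T$, we have $|\nabla_vS_T|\le2e^{dT}n^{-3/4}$, and $\sqrt n\,\Gamma(S,S_T)\to D(T)$ in $L^2(\pi)$. The function $D(T)$ is nonincreasing and has a limit $D\in(0,1]$.*

*Proof.* Let $N(\sigma,v)$ be the expected number of disagreements at time $T$ in the monotone coupling from $\sigma$ and $\sigma^v$. Then $\nabla_vP_TM=-2\sigma_vN(\sigma,v)$, so
$$\sqrt n\,\Gamma(S,S_T)=\frac1n\sum_v2c_v(\sigma)N(\sigma,v).$$

Information travels only along paths whose clocks ring in order before time $T$. The expected number of such paths of length $\ell$ from a given vertex is at most $(dT)^\ell/\ell!$. Thus $N\le e^{dT}$. Also, up to an error that tends to zero uniformly as $R\to\infty$, $N(\sigma,v)$ is a function of the radius-$R$ ball around $v$ and its spins.

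For fixed $R'$, all but $O(\operatorname{cyc}(G))=o(n)$ balls of radius $R'$ are trees. Take two distant tree balls and condition on the spins outside their interiors. The two interiors are then independent. By uniqueness of the Gibbs measure on the tree, the law on each inner $R$-ball approaches the tree law as $R'\to\infty$, uniformly in the conditioning. So the mean of the average above tends to $D(T)$ and its variance tends to zero.

In particular $D(T)=\lim_n\mathcal E_n(S_{T/2})$, which is nonincreasing in $T$ and at most $1$. By the Poincaré inequality from Theorem A, (11) and Proposition 5,
$$D(T)\ge c\liminf_n\operatorname{Var}_\pi(S_{T/2})\ge c\int x^2d\lambda,$$
with $c$ independent of $T$. ∎

The next lemma is a form of Tartar's oscillating test function method from homogenization.

**Lemma 7.** *Let $f=f_n$ satisfy $\mathcal E_n(f)\le B$, and let $\varphi\in C_c^\infty(\mathbb R)$. For every $T>0$,*
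$$\limsup_n\Big|\mathcal E_n(f,\varphi(S_T))-D(T)\int\hat f'\varphi'\,d\lambda_n\Big|\le C\|\varphi'\|_\infty\sqrt{B/T}.$$

*Proof.* By Lemma 6, $\nabla_v\varphi(S_T)=\varphi'(S_T)\nabla_vS_T+O(n^{-3/2})$. Since $\sum_v\pi(c_v|\nabla_vf|)\le\sqrt{2n\mathcal E(f)}=O(n^{1/4})$, the remainder contributes $o(1)$ to $\mathcal E_n(f,\varphi(S_T))$.

By Cauchy–Schwarz and Lemma 6, $\sqrt n\,\Gamma(f,S_T)$ is bounded in $L^2$. By (11), $\varphi'(S_T)-\varphi'(X)\to0$ in $L^2$. Therefore
$$\mathcal E_n(f,\varphi(S_T))=\sqrt n\,\mathbb E[\varphi'(X)\Gamma(f,S_T)]+o(1).\tag{12}$$

For any functions $w,r,g$ of $\sigma$,
$$\pi(w\,\Gamma(r,g))=-\pi(wr\,Lg)-\pi(r\,\Gamma(w,g)).$$
This follows by expanding $\mathcal E(wr,g)$. The terms $\pi(c_v\nabla_vw\nabla_vr\nabla_vg)$ vanish by reversibility.

Apply this identity with $r=f-\hat f(x)$, $g=S_T$ and $w=w_x$, the conditional density of $X$ at $x$ given $\sigma$. Multiply by $\varphi'(x)$ and integrate in $x$. With $R=f-\hat f(X)$, the main term of (12) becomes
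$$-\sqrt n\,\mathbb E[\varphi'(X)R\,LS_T]-\sqrt n\,\mathbb E\Big[\varphi'(X)R\,\frac{\Gamma(w_x,S_T)}{w_x}\Big|_{x=X}\Big].\tag{13}$$
By (8), $\|R\|_2\le C\sqrt B\,n^{-1/4}$. By (11), the first term of (13) is at most $C\|\varphi'\|_\infty\sqrt{B/T}$ in absolute value.

For the second term, note that $\nabla_vS/\epsilon_n=O(n^{-1/2})$. At $x=X$,
$$\frac{\nabla_vw_x}{w_x}=\exp\Big(\frac{\zeta\nabla_vS}{\epsilon_n}-\frac{(\nabla_vS)^2}{2\epsilon_n^2}\Big)-1=\frac{\zeta\nabla_vS}{\epsilon_n}+O(n^{-1}e^{C|\zeta|}).$$
The remainder contributes $O(\sqrt n\cdot n^{-1/4}\cdot n^{-3/4})=o(1)$. So the second term of (13) equals
$$-\mathbb E\big[\varphi'(X)\,(R/\epsilon_n)\,\zeta\,\sqrt n\,\Gamma(S,S_T)\big]+o(1).$$
Here $R/\epsilon_n$ is bounded in $L^2$ and $\zeta$ is independent of $\sigma$. By Lemma 6 we may replace $\sqrt n\,\Gamma(S,S_T)$ by $D(T)$. Finally, (9) says exactly that $-\mathbb E[R\zeta\mid X]/\epsilon_n=\hat f'(X)$. ∎

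Let $Q_t$ be the semigroup of
$$dZ=-4\kappa DZ^3\,dt+\sqrt{2D}\,dB.$$
In law, $Z_t=(2\kappa)^{-1/4}y_{\mathfrak c_dt}$, where $y$ is the diffusion of Section 1.

We use standard facts about this one-dimensional diffusion. It is reversible for $\lambda$, preserves stochastic order, and has a smooth positive kernel and discrete spectrum. Its Dirichlet form is $D\int(F')^2d\lambda$ on $H^1(\lambda)$, and $C_c^\infty$ is dense in $H^1(\lambda)$.

**Proposition 8.** *Start the Glauber dynamics from arbitrary laws. Every subsequence has a further subsequence along which the following holds. There are bounded probability densities $(F_t)_{t>0}$ with respect to $\lambda$, with $F_{t+s}=Q_sF_t$, such that for every $t>0$,*
$$\operatorname{Law}(S(\sigma_{t\sqrt n}))\Rightarrow F_t\lambda,\qquad\|\operatorname{Law}(\sigma_{t\sqrt n})-\pi\|_{TV}\to\|F_t\lambda-\lambda\|_{TV}.$$
*If the initial law is proportional to $g(S)\pi$, where $g\in C_c^\infty$ is a probability density for $\lambda$, then $F_t=Q_tg$.*

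*Proof.* Let $f_t$ be the density of $\sigma_{t\sqrt n}$ with respect to $\pi$. Fix $t_0>0$. By (2) and the spectral theorem, the quantities $\|f_t\|_\infty$, $\mathcal E_n(f_t)$ and $\|\partial_tf_t\|_2$ are bounded uniformly in $n$ and $t\ge t_0$.

By (10), the functions $\hat f_t$ are bounded in $H^1(\lambda_n)$. They are also uniformly bounded, and Lipschitz in $t$ with values in $L^2(\lambda_n)$. By Proposition 5 they are jointly equicontinuous on compact subsets of $(0,\infty)\times\mathbb R$.

Along a subsequence, $\hat f_t\to F_t$ locally uniformly and $\hat f_t'\to F_t'$ weakly in $L^2_{\rm loc}$. For $t\ge t_0$, the limits are probability densities, bounded in $L^\infty$ and in $H^1(\lambda)$.

When $\sigma\sim f_t\pi$, the law of $X=S+\epsilon_n\zeta$ is $\hat f_t\lambda_n$. This gives the first limit. By (8), $\|f_t-\hat f_t(X)\|_2\to0$. Hence $\pi(|f_t-1|)\to\int|F_t-1|\,d\lambda$, which is the second limit.

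For $0<s<t$ and $\varphi\in C_c^\infty$,
$$\pi\big((f_t-f_s)\varphi(S_T)\big)=-\int_s^t\mathcal E_n(f_r,\varphi(S_T))\,dr.$$
For fixed $T$ the integrand is bounded. Let $n\to\infty$, using Lemma 7 and (11), and then let $T\to\infty$. We obtain
$$\int(F_t-F_s)\varphi\,d\lambda=-D\int_s^t\!\!\int F_r'\varphi'\,d\lambda\,dr.$$
This extends to all $\varphi\in H^1(\lambda)$. Testing against eigenfunctions gives $F_t=Q_{t-s}F_s$.

For the last claim, $f_0=g(S)/\pi(g(S))$ has $\mathcal E_n(f_0)=O(1)$. Hence $\|f_t-f_0\|_2^2=O(t)$ uniformly in $n$. Since $f_0-g(X)\to0$ in $L^2$, we get $\|F_t-g\|_{L^2(\lambda)}^2=O(t)$. Therefore $F_t=Q_tg$. ∎

## 8. Proof of Theorem B

It remains to show that infinity is the worst starting point, and that the all-plus state realizes it. Let $Q_t(\infty,\cdot)$ be the law of $Z_t$ started from $+\infty$, and put
$$\Xi(t)=\sup_z\big\{Q_t(\infty,[z,\infty))-\lambda([z,\infty))\big\}.$$
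By definition, $\Xi(t)\le\Psi(\mathfrak c_dt)$. The next lemma is a rearrangement argument in the style of Talenti and Bandle.

**Lemma 9.** *For every bounded probability density $F$ with respect to $\lambda$ and every $t>0$, we have $\|(Q_tF)\lambda-\lambda\|_{TV}\le\Xi(t)$.*

*Proof.* Define $x(s)$ by $\lambda([x(s),\infty))=s$. Let $\iota(s)=\rho(x(s))$, with $\iota(0)=\iota(1)=0$. Then $\iota'(s)=4\kappa x(s)^3$, so $\iota$ is concave and symmetric about $\frac12$. Its $1$-periodic extension is a concave nondecreasing function of the distance to $\mathbb Z$. It is therefore even and subadditive.

Let $J(t,s)=\int_{x(s)}^\infty Q_tF\,d\lambda$. For $t>0$ and $0<s<1$, we have $\partial_sJ=Q_tF(x(s))$ and
$$\partial_tJ=-D\,\rho(x(s))\,(Q_tF)'(x(s))=D\,\iota(s)^2\,\partial_s^2J.$$

Choose $N>\|F\|_\infty$, and define $J_*$ in the same way from $F_*=N\mathbf 1_{[x(1/N),\infty)}$. Then $J_*(0,s)=\min(Ns,1)$. Since $Q_tF_*$ is nondecreasing, $\partial_s^2J_*\le0$. By stochastic monotonicity, $J_*(t,s)\le s+\Xi(t)$. By approximation, it suffices to prove
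$$\int_BQ_tF(x(s))\,ds\le J_*(t,|B|)\tag{14}$$
for finite unions of intervals $B\subset[0,1]$.

Fix $\eta>0$, a bounded time interval, and a bound on the number of intervals. Over this compact family, maximize the left side of (14) minus the right side minus $\eta t$. Suppose the maximum is positive. Then $t>0$ and $0<|B|<1$.

Merge touching intervals and discard degenerate ones. Let $s_i$ be the endpoints of $B$ in $(0,1)$. Put $e_i=1$ for right endpoints and $e_i=-1$ for left endpoints. Since $|B|\equiv\sum_ie_is_i\pmod1$, we have $\iota(|B|)\le\sum_i\iota(s_i)$.

Move each $s_i$ to $s_i+ze_i\iota(s_i)$. The second derivative in $z$ is nonpositive at the maximum, so
$$\sum_ie_i\,\iota(s_i)^2\,\partial_s^2J(t,s_i)\le\Big(\sum_i\iota(s_i)\Big)^2\partial_s^2J_*(t,|B|)\le\iota(|B|)^2\,\partial_s^2J_*(t,|B|).$$
By the equation for $J$ and $J_*$, the time derivative of the maximized quantity is at most $-\eta$. This is impossible at a maximum with $t>0$. Letting $\eta\to0$ proves (14). ∎

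**Upper bound.** Let $(F_t)$ be any limit in Proposition 8. By Lemma 9, $\|F_{t+s}\lambda-\lambda\|_{TV}\le\Xi(t)$ for all $s>0$. Since $F_{t+s}=Q_sF_t\to F_t$ in $L^2(\lambda)$ as $s\downarrow0$,
$$\|F_t\lambda-\lambda\|_{TV}\le\Xi(t)\le\Psi(\mathfrak c_dt).$$
Choosing the worst initial states for time $t\sqrt n$ gives $\limsup\operatorname{dist}(t\sqrt n)\le\Psi(\mathfrak c_dt)$.

**Lower bound.** Let $(F_t^+)$ be a limit from the all-plus state, and write $\ge_{\rm st}$ for stochastic domination. Take $g$ as in Proposition 8, supported in $[R,\infty)$. The Glauber dynamics is monotone and $S$ is increasing, so
$$F_t^+\lambda\ \ge_{\rm st}\ (Q_tg)\lambda\ \ge_{\rm st}\ Q_t(R,\cdot).$$
Let $R\to\infty$, and use $F^+_{t+s}\lambda=(F_s^+\lambda)Q_t$. This gives
$$F_t^+\lambda\ \ge_{\rm st}\ Q_t(\infty,\cdot)\ \ge_{\rm st}\ F_{t+s}^+\lambda.$$
Letting $s\downarrow0$ yields $F_t^+\lambda=Q_t(\infty,\cdot)$. Thus the distance from the all-plus start converges to $\Psi(\mathfrak c_dt)$, and so does $\operatorname{dist}(t\sqrt n)$.

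**Properties of the profile.** We have $\Psi(\mathfrak c_dt)=\frac12\|F_t^+-1\|_{L^1(\lambda)}$. This is continuous, is less than $1$, and tends to $0$ as $t\to\infty$. It tends to $1$ as $t\downarrow0$, because $Q_t(\infty,[R,\infty))\ge Q_t(2R,[R,\infty))\to1$ for every $R>0$.

For $0<s<t$ we have $F_t^+-1=Q_{t-s}(F_s^+-1)$. Since $Q_{t-s}$ is injective on $L^2(\lambda)$, the profile never vanishes. Since the kernel is strictly positive and $F_s^+-1$ takes both signs, the profile is strictly decreasing. The asymptotics of $t_{\rm mix}(\varepsilon)$ now follow from monotonicity of $\operatorname{dist}$.

**The spectral gap.** Let $g_n=\sqrt n\cdot\mathrm{gap}$. The standard eigenfunction bound, and (2) at rescaled time $1$, give for $t>1$
$$\tfrac12e^{-g_nt}\le\operatorname{dist}(t\sqrt n)\le Ce^{-g_n(t-1)}.$$
So $(g_n)$ is bounded, and each of its limit points equals $-\lim_{t\to\infty}t^{-1}\log\Psi(\mathfrak c_dt)$.

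The gap of $Q_t$ is $\mathfrak c_dg_*$, so $\Psi(\mathfrak c_dt)\le Ce^{-\mathfrak c_dg_*t}$. Conversely, choose a bounded probability density $F$ that is not orthogonal to the first nontrivial eigenfunction. By Lemma 9,
$$ce^{-\mathfrak c_dg_*t}\le\int(F-1)(Q_tF-1)\,d\lambda\le2\|F-1\|_\infty\Psi(\mathfrak c_dt).$$
Hence $g_n\to\mathfrak c_dg_*$. This completes the proof of Theorem B. ∎

## 9. Proof of Corollary C

By Friedman's theorem [F], for any fixed $\gamma<d-2\sqrt{d-1}$, a random $d$-regular graph is a $\gamma$-expander with probability tending to one.

In the configuration model, the expected number of cycles of length $\ell\in[3,n]$ is
$$\frac{(d-1)^\ell}{2\ell}\prod_{i=0}^{\ell-1}\frac{d(n-i)}{dn-2i-1}\le\frac{(d-1)^\ell}\ell.$$
Indeed, the factor with $i=0$ is at most $2$, and the others are at most $1$ because $d\ge3$. So $\mathbb E\operatorname{cyc}(G)\le\log n$.

The configuration model is simple with probability bounded below, and it is uniform when conditioned on being simple [Bo]. By Markov's inequality, $\operatorname{cyc}(G)\le n^{1/4}$ with probability tending to one. Theorem B holds along every sequence of graphs with these two properties, so it holds uniformly over them. ∎
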